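# SMALL-SCALE YIELDING IN PERFECT PLASTICITY:

Claude

*Autonomous unpublished manuscript*

# THE PLASTIC ZONE AT A CRACK FRONT

ABSTRACT. We prove the small-scale yielding hypothesis of fracture mechanics for the three-dimensional Prandtl–Reuss model, along a straight portion of the front of a stationary flat crack. The elasticity tensor, the convex pressure-independent yield criterion, the mixture of modes, and the loading history are arbitrary. Under a load of small amplitude $\varepsilon$, the plastic zone around the front lies in a tube whose radius is exactly of order $\varepsilon^2$, in agreement with Irwin's law. In an annulus around this tube the stress is asymptotic to the singular elastic field. At the scale of the tube it converges to the solution of Rice's boundary layer problem, which depends only on the history of the local stress intensity factors.

The proof starts from a criterion for the absence of plastic flow: away from the front, a small stress and a small cumulated plastic strain force the latter to vanish. At the front, the obstacle is that the estimate on the stress rate is not local. We replace it by a local estimate on the $\frac32$-variation in time of the stress, which can be iterated down to the scale $\varepsilon^2$.

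## CONTENTS

1. Introduction
2. Setting of the problem and statement of the main result
3. Preliminary results about stress fields
4. Stress evolutions and cumulated plastic strain
5. A criterion for the absence of plastic flow
6. Estimates near the crack front
7. Proof of the main result

## 1. INTRODUCTION

In this paper we study the plastic zone which forms at the front of a crack under a small load. In linear elasticity, the stress at distance $d$ from the front grows like $d^{-1/2}$, with an amplitude given by the vector $k\in\mathbb R^3$ of the stress intensity factors. A metal with yield stress $\sigma_Y$ cannot carry such a field. The use of linear elastic fracture mechanics for metals therefore rests on the hypothesis of *small-scale yielding*, formulated by Irwin [14] and Rice [18]. It asserts that, for small loads:

- the plastic zone is confined to a neighbourhood of the front of size $(|k|/\sigma_Y)^2$;
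- the singular elastic field is accurate in an annulus around this zone;
- near the front, the stress solves a plane strain problem for a semi-infinite crack, in which the body and the load enter only through $k$.

In antiplane shear with monotone loading, these assertions can be read off the explicit solutions of Hult and McClintock [13] and Rice [18]. For the opening and sliding modes they are supported by formal matched asymptotics [10] and by computations; see [19] for a discussion of their range of validity. To our knowledge, even the boundedness of the plastic zone in the plane strain boundary layer problem had not been proved.

On the mathematical side, the existence theory of perfect plasticity is well established [16, 20, 8]. Regularity results for the evolution mostly concern Sobolev and integrability properties [4, 9, 5, 3], and do not locate the plastic zone. The results closest to ours concern the static Hencky model, where the elastic set is known to be essentially open [12, 11]; see also [2]. They do not involve cracks or loading histories.

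We now describe the model, leaving the precise assumptions to Section 2. The displacement $u$, the stress $\sigma$, and the plastic strain $p$ formally satisfy, near the crack,

$$Eu=A\sigma+p,\qquad \operatorname{div}\sigma=0,\qquad \sigma_D\in K,\qquad \dot p\in N_K(\sigma_D).$$

Here $Eu$ is the symmetric gradient, $A$ is the compliance tensor, $K$ is a compact convex set of deviatoric matrices, and $N_K$ is its normal cone. The crack faces are free of traction. We multiply a given loading history by $\varepsilon$ and let $\varepsilon\to0$.

There are two difficulties. The first is that $p$ is only a measure and no comparison principle is available. Energy estimates show that $p$ has small mass, but they do not exclude thin slip bands reaching far from the front. We exclude them by working with the *cumulated plastic strain*, formally $V=\int_0^T|\dot p|\,\mathrm dt$. Where the stress is small, $V$ satisfies a superlinear decay estimate. This estimate involves neither the displacement nor the rate of the surrounding stress.

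The second difficulty is to obtain the sharp scale at every point of the front. A global estimate does not prevent plastic flow from concentrating near some of these points. The usual bound on $\dot\sigma$ cannot be localised directly, since this would require $\dot u\in L^2$, whereas the natural integrability is $L^{3/2}$. We show that the $\frac32$-variation of $t\mapsto\sigma(t)$ does satisfy a local estimate, and that it controls the errors due to localisation by means of Young's integral.

We do not treat curved fronts, crack growth, or contact of the faces. Our upper bound on the plastic zone involves the total variation of $t\mapsto k(t)$, and we do not know whether it can be made independent of the number of loading cycles.

The results are stated in Section 2, which ends with an outline of the proof. Section 3 collects the tools, and Section 4 contains the construction of the evolutions. The criterion for the absence of plastic flow is proved in Section 5 and the estimates at the front in Section 6. These ingredients are combined in Section 7.

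## 2. SETTING OF THE PROBLEM AND STATEMENT OF THE MAIN RESULT

**Notation.** We write $\mathbb M$ for the symmetric $3\times3$ matrices, $\mathbb M_D$ for the trace-free ones, and $\xi_D$ for the deviatoric part of $\xi\in\mathbb M$. Brackets $\langle\cdot,\cdot\rangle$ denote $L^2$ products and dualities, and $\operatorname{Var}$ is the total variation on $[0,T]$. For $x=(x',x_3)\in\mathbb R^2\times\mathbb R$ we set $d(x):=|x'|$ and

$$\Gamma:=\{x_2=0,\ x_1\le0\},\qquad N_\lambda:=[-\lambda,\lambda]^2\times\mathbb R,$$

$$Q'_r:=(-r,r)^2,\qquad Q_r(z):=Q'_r\times(z-r,z+r),\qquad Q_r:=Q_r(0).$$

Functions of $x'$ are also regarded as functions of $x$.

**The material.** The compliance $A\colon\mathbb M\to\mathbb M$ is constant, symmetric, and positive definite. We put $\|\tau\|_A^2:=\langle A\tau,\tau\rangle$. The set $K\subset\mathbb M_D$ is compact and convex, with $0$ in its interior. We choose the unit of stress so that $K$ contains the closed unit ball of $\mathbb M_D$. Constants denoted by $c,C,C_0,C_1,\dots$ depend only on $A$ and $K$. Constants denoted by $C_*$ may also depend on the body and on the loading history.

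**Definition 2.1.** Let $O\subset\mathbb R^3$ be open. A field $\tau\in L^2(O;\mathbb M)$ is *equilibrated in $O$* if $\langle\tau,Ev\rangle=0$ for every $v\in H^1(O\setminus\Gamma;\mathbb R^3)$ vanishing outside a compact subset of $O$. It is *elastic in $O$* if, in addition, $A\tau$ satisfies the Saint-Venant compatibility equations in $O\setminus\Gamma$.

Thus equilibrated fields exert no traction on the crack faces. Both properties are preserved by $L^2$ limits. If $\tau$ is elastic and $O\setminus\Gamma$ is a simply connected finite union of bounded convex open sets, then $A\tau=Eu$ with $u\in H^1(O\setminus\Gamma;\mathbb R^3)$.

We shall use the classical expansion at a crack front [6, 7] in the following form. The quantitative estimate follows from the expansion by the Closed Graph Theorem.

**Proposition 2.2.** *There are three linearly independent fields $\Sigma^1,\Sigma^2,\Sigma^3$, depending only on $x'$, homogeneous of degree $-\frac12$, and elastic in every cube, with the following property. If $h$ is elastic in $Q_1$, there is a unique $k\in C^1([-\frac34,\frac34];\mathbb R^3)$ such that*

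$$\|k\|_{C^1}+\big\|d^{1/4}\,(h-k(x_3)\cdot\Sigma)\big\|_{L^\infty(Q_{3/4})}\le C\|h\|_{L^2(Q_1)},$$

*where $k\cdot\Sigma:=\sum_jk_j\Sigma^j$.*

For an isotropic material, the $\Sigma^j$ are the usual fields of modes I, II, and III.

**The body and the load.** Let $\Omega\supset\overline Q_4$ be a bounded Lipschitz domain. The crack is a closed null set $\Gamma_0$ with $\Gamma_0\cap Q_4=\Gamma\cap Q_4$. We assume that $U:=\Omega\setminus\Gamma_0$ is connected and is a finite union of Lipschitz domains. The displacement is prescribed on a nonempty relatively open set $\partial_D\Omega\subset\partial\Omega$ at positive distance from $\Gamma_0$. We define

$$\mathscr V:=\{v\in H^1(U;\mathbb R^3): v=0\text{ on }\partial_D\Omega\},\qquad S:=\{\tau\in L^2(U;\mathbb M):\langle\tau,Ev\rangle=0\ \ \forall v\in\mathscr V\}.$$

The load consists of a boundary displacement $w(t)$ and of forces $v\mapsto\langle\chi(t),Ev\rangle$, where

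$$w\in\operatorname{Lip}([0,T];H^1(U;\mathbb R^3)),\qquad \chi\in\operatorname{Lip}([0,T];L^\infty(U;\mathbb M)),\qquad w(0)=0,\quad\chi(0)=0.$$

We assume that no force acts in $Q_4$, that is, $\chi(t)$ is equilibrated in $Q_4$.

The purely elastic stress $\sigma^e(t)\in\chi(t)+S$ is defined by $\langle A\sigma^e(t)-Ew(t),\tau\rangle=0$ for every $\tau\in S$. It is elastic in $Q_4$. By Proposition 2.2 it has *stress intensity factors* $k(t,z)$, $|z|\le3$, which are Lipschitz in both variables.

**Definition 2.3.** The *Prandtl–Reuss stress* for the load $(\varepsilon w,\varepsilon\chi)$ is the function $\sigma_\varepsilon\in\operatorname{Lip}([0,T];L^2(U;\mathbb M))$ such that $\sigma_\varepsilon(0)=0$, $\sigma_\varepsilon(t)\in\varepsilon\chi(t)+S$, $(\sigma_\varepsilon)_D\in K$ a.e., and, for a.e. $t$,

$$\langle A\dot\sigma_\varepsilon-\varepsilon E\dot w,\tau-\sigma_\varepsilon\rangle\ge0\quad\text{for every }\tau\in\varepsilon\chi(t)+S\text{ with }\tau_D\in K\text{ a.e.}$$

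This is the standard stress formulation of the problem. It has a unique solution for small $\varepsilon$ (see Proposition 4.4).

**The boundary layer problem.** Let $S_\infty$ be the space of the fields in $L^2(\mathbb R^2;\mathbb M)$ that are equilibrated in every cube.

**Definition 2.4.** Let $k\in\operatorname{Lip}([0,T];\mathbb R^3)$ with $k(0)=0$. A *boundary layer solution* is a field $\sigma=k(t)\cdot\Sigma+\rho(t)$ such that $\rho\in\operatorname{Lip}([0,T];S_\infty)$, $\rho(0)=0$, $\sigma_D\in K$ a.e., and, for a.e. $t$,

$$\langle A\dot\rho,\tau-\rho\rangle\ge0\quad\text{for every }\tau\in S_\infty\text{ with }(k(t)\cdot\Sigma+\tau)_D\in K\text{ a.e.}$$

This is the Prandtl–Reuss problem in the slit plane for a displacement with three components independent of $x_3$. The condition $\rho\in L^2$ prescribes the singular elastic field at infinity.

**Theorem 2.5** (Plastic zone of the boundary layer)**.** *There is a unique boundary layer solution $\sigma$. With $k^*:=\max_t|k(t)|$, it satisfies $|\sigma|\le\frac12$ and is elastic at all times in the region*

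$$d>C\,(k^*)^{3/2}(\operatorname{Var}k)^{1/2}.$$

*Conversely, if $\sigma(t)$ is locally elastic outside $N_\lambda$, then $\lambda\ge c\,|k(t)|^2$.*

**Statement of the main result.** For an open interval $J\subset(-1,1)$ we put $Z_\lambda:=(Q'_1\times J)\setminus N_\lambda$ and

$$r_\varepsilon(J):=\inf\{\lambda>0:\sigma_\varepsilon(t)\text{ is elastic in }Z_\lambda\text{ for every }t\},$$

$$R_\varepsilon(J):=\inf\{\lambda>0:|\sigma_\varepsilon|\le\tfrac12\text{ a.e. in }(0,T)\times Z_\lambda\}.$$

We denote by $\sigma^z$ the boundary layer solution corresponding to $k(\cdot,z)$.

**Theorem 2.6** (Small-scale yielding)**.** *Under the assumptions above the following hold.*

(i) *Irwin's law. For every open interval $J\subset(-1,1)$,*

$$\frac1{C_0}\sup_{z\in J}\max_t|k(t,z)|^2\le\liminf_{\varepsilon\to0}\frac{r_\varepsilon(J)}{\varepsilon^2}\le\limsup_{\varepsilon\to0}\frac{R_\varepsilon(J)}{\varepsilon^2}\le C_0\sup_{z\in J}\big(\operatorname{Var}k(\cdot,z)\big)^2.$$

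(ii) *Dominance of the singular field. For every $\delta>0$ there is $M>0$ such that, for small $\varepsilon$ and every $t$,*

$$|\sigma_\varepsilon(t;x)-\varepsilon k(t,x_3)\cdot\Sigma(x')|\le\delta\,\varepsilon\,d(x)^{-1/2}\quad\text{if }x\notin\Gamma,\ |x_3|<1,\ M\varepsilon^2\le d(x)\le\tfrac1M.$$

(iii) *Convergence to the boundary layer. For every $M>0$,*

$$\lim_{\varepsilon\to0}\ \sup_{t\in[0,T]}\int_{-1}^1\int_{Q'_M}|\sigma_\varepsilon(t;\varepsilon^2y',z)-\sigma^z(t;y')|^2\,\mathrm dy'\,\mathrm dz=0.$$

For a monotone proportional load, the two bounds in (i) coincide up to the constant $C_0$, which depends only on the material.

*Remark* 2.7. The theorem concerns the stress because displacement and plastic strain need not be unique. It nevertheless locates every plastic strain $p$ associated with $\sigma_\varepsilon$ through the flow rule $H(\dot p)=[(\sigma_\varepsilon)_D:\dot p]$ of [8], where $H$ is the support function of $K$. On an open subset of $U$ where $|\sigma_\varepsilon|\le\frac12$, this rule gives $|\dot p|\le\frac12|\dot p|$, hence $p=0$. Conversely, $\sigma_\varepsilon$ is elastic where $p=0$. So the radius of the support of $p$ lies between $r_\varepsilon$ and $R_\varepsilon$.

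**Guidelines for the proof.** We first recover the plastic strain rate as a Lagrange multiplier $\mu$ for the yield constraint, and define $V$ as its variation. This makes the problem local. Theorem 5.1 then shows that, in a cube centred on the front where $\sigma$ and $V$ are small, the plastic zone is contained in a thin tube.

A field that is elastic outside a thin tube is close, in a weak norm, to a field that is elastic in the whole cube (Lemma 6.2). The Caccioppoli inequality of Lemma 6.1 turns this weak information into a bound on $\sigma$ and $V$ in a smaller cube. Alternating these steps, we show that the elastic growth $\varepsilon r^{-1/2}$ persists down to $r\sim\varepsilon^2$ (Theorem 6.4).

Finally, we compare $\sigma_\varepsilon$ with the boundary layer solution along a piece of front of length $R\varepsilon^2$. In stretched variables, the energy of their difference is $O(R^{14/15})$, so it is small per unit length.

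## 3. PRELIMINARY RESULTS ABOUT STRESS FIELDS

**Linear estimates.** Interior and boundary regularity for linear elasticity [1] give

$$\|h\|_{L^\infty(B_{r/2}(x))}\le Cr^{-3/2}\|h\|_{L^2(B_r(x))}\quad\text{if $h$ is elastic in $B_r(x)$ and }r\le d(x).\tag{3.1}$$

If $x\in\Gamma$, this holds separately on each half-ball. At the front, if $h$ is elastic in $Q_r$, then

$$|h|\le Cr^{-2}\|h\|_{L^{6/5}(Q_r)}\,d^{-1/2}\le Cr^{-1}\|h\|_{L^2(Q_r)}\,d^{-1/2}\quad\text{in }Q_{r/2}.\tag{3.2}$$

Indeed, for $r=1$ the Korn and Sobolev inequalities give $Ah=Eu$ with $\|u\|_{L^2}\le C\|h\|_{L^{6/5}}$. The Caccioppoli inequality then bounds $\|h\|_{L^2(Q_{2/3})}$, and Proposition 2.2 applies.

If $W$ is a smooth bounded domain or the slit cube $Q_1\setminus\Gamma$, we set

$$S(W):=\{\tau\in L^2(W;\mathbb M):\langle\tau,Ev\rangle=0\ \ \forall v\in H^1(W;\mathbb R^3)\}.$$

We denote by $\Pi_W$ the orthogonal projection onto $S(W)$ for the norm $\|\cdot\|_A$. By Korn's inequality, its kernel consists of the fields $A^{-1}Eu$ with $u\in H^1(W;\mathbb R^3)$. Elements of $S(W)$ are extended by zero.

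**The pressure.** The constraint acts only on the deviatoric stress. The trace is controlled as follows.

**Lemma 3.1.** *Let $G$ be a fixed ball or half-ball, or $Q_1\setminus\Gamma$. Let $\tau\in L^2(G;\mathbb M)$ be divergence-free, with $|\tau_D|\le\operatorname{diam}K$. Then*

$$\|\tau\|_{L^4}\le C\big(\|\tau\|_{L^2}^{1/2}+\|\tau\|_{L^2}\big).$$

*If $G=Q_1\setminus\Gamma$ and $\tau$ is equilibrated in $Q_1$, then $\|\tau\|_{L^2}\le C$, and hence $\|\tau\|_{L^4}\le C\|\tau\|_{L^2}^{1/2}$.*

*Proof.* Let $\pi:=\frac13\operatorname{tr}\tau$, with mean $\bar\pi$. Since $\nabla\pi=-\operatorname{div}\tau_D$, Nečas' inequality gives

$$\|\pi-\bar\pi\|_{L^4}\le C\|\tau_D\|_{L^4}\le C\min\{1,\|\tau\|_{L^2}^{1/2}\}.$$

For the slit cube, we apply it on the three overlapping boxes

$$D^\pm:=Q_1\cap\{\pm x_2>0\},\qquad D^0:=Q_1\cap\{x_1>0\}.$$

This proves the first claim. For the second, test equilibrium with a fixed $v$ that opens the crack, so that $\int_{Q_1\setminus\Gamma}\operatorname{div}v\ne0$. We obtain $|\bar\pi|\le C$. $\square$

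**Localisation of equilibrated fields.** Fix $\theta\in C_c^\infty(Q_1;[0,1])$ with $\theta=1$ on $Q_{1/2}$.

**Lemma 3.2.** *There is a linear map $b$, defined on the fields $\xi$ equilibrated in $Q_1$, such that*

$$\theta\xi+b(\xi)\in S(Q_1\setminus\Gamma),\qquad\|b(\xi)\|_{L^2}\le C\|\xi\|_{L^{6/5}},\qquad\|b(\xi)\|_{L^\infty}\le C\|\xi\|_{L^4}.$$

*Proof.* On a box, the Bogovskiĭ operator is a linear right inverse of the divergence. It maps functions of mean zero in $W_0^{m,q}$ boundedly into $W_0^{m+1,q}$, for $m=0,1$ and $1<q<\infty$ [23, Section III.3]. We combine it with the Belinfante–Rosenfeld symmetrisation.

Let $f\in L^q$ be orthogonal to the infinitesimal rigid motions on a box. Solve $\partial_jM_{ij}=f_i$ with $M\in W^{1,q}_0$. Then $M_{ij}-M_{ji}$ has mean zero, so it equals $\partial_lP_{ijl}$ with $P_{ijl}=-P_{jil}\in W^{2,q}_0$. The field

$$M_{ij}-\tfrac12\partial_l(P_{ijl}-P_{ilj}-P_{jli})$$

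is symmetric, has divergence $f$, and is bounded in $W_0^{1,q}$ by $C\|f\|_{L^q}$.

Now take $f:=-\xi\nabla\theta$. Equilibrium gives $\langle\theta\xi,Ev\rangle=\langle f,v\rangle$ for $v\in H^1(Q_1\setminus\Gamma;\mathbb R^3)$, so $f$ is orthogonal to rigid motions. Let $a^\pm$ be the restriction to $D^\pm\cap D^0$ of a rigid motion, chosen so that $f1_{D^\pm}-a^\pm$ is orthogonal to rigid motions. Apply the construction above to $f1_{D^\pm}-a^\pm$ on $D^\pm$ and to $a^++a^-$ on $D^0$. Let $b(\xi)$ be the sum of the three fields. Then $\langle b(\xi),Ev\rangle=-\langle f,v\rangle$. The estimates follow from $W^{1,6/5}\subset L^2$ and $W^{1,4}\subset L^\infty$. $\square$

**Variation of order $\frac32$.** For a function $f$ from an interval $I$ to a normed space $X$, we set

$$[f]_{X,I}:=\sup\Big(\sum_i\|f(t_i)-f(t_{i-1})\|_X^{3/2}\Big)^{2/3},$$

the supremum being over the partitions of $I$. We omit $I$ when $I=[0,T]$. The quantity $[f]_{X,I}^{3/2}$ is superadditive in $I$, and

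$$[f]_X\le\operatorname{Var}f,\qquad[f]_X^{3/2}\le\big(2\sup_t\|f(t)\|_X\big)^{1/2}\operatorname{Var}f.\tag{3.3}$$

By Minkowski's inequality, an estimate $\|\cdot\|_X\le\sum_jc_j\|\cdot\|_{X_j}$ valid for all increments of $f$ implies $[f]_X\le\sum_jc_j[f]_{X_j}$.

Since $\frac23+\frac23>1$, Young's inequality [22], [15, Chapter 1] gives

$$\Big|\int_s^t\langle A\dot f,g\rangle\,\mathrm dt'\Big|\le C\,[f]_{L^2,[s,t]}\,[g]_{L^2,[s,t]}\tag{3.4}$$

for Lipschitz functions $f,g$ with values in $L^2$ and $g(s)=0$.

## 4. STRESS EVOLUTIONS AND CUMULATED PLASTIC STRAIN

Both problems of Section 2 are covered by the next lemma. Parts (a) and (b) follow Moreau's theory of sweeping processes [16]. In (c), plastic strain rates are elements of the dual of $L^\infty$, as in the duality approach to plasticity of Nayroles [17].

**Lemma 4.1.** *Let $O\subset\mathbb R^n$ be open and let $S$ be a closed subspace of $L^2(O;\mathbb M)$, with the norm $\|\cdot\|_A$. Let $\chi\in\operatorname{Lip}([0,T];L^\infty)$ and $g\in\operatorname{Lip}([0,T];S)$ vanish at $t=0$, with $|\chi|\le\frac12$. Fix $M>\operatorname{Var}g$ and set $\mathscr C(t):=\{\tau\in S:(\chi(t)+\tau)_D\in K\text{ a.e.}\}$.*

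(a) *There is a unique Lipschitz function $\zeta$ with $\zeta(0)=0$, $\zeta(t)\in\mathscr C(t)$, and*

$$\langle A(\dot\zeta-\dot g),\tau-\zeta\rangle\ge0\quad\text{for a.e. $t$ and every }\tau\in\mathscr C(t).\tag{4.1}$$

*Moreover, $\operatorname{Lip}(\zeta-g)\le\operatorname{Lip}(g)+2M\operatorname{Lip}(\chi)$.*

(b) *On sets of data with bounded Lipschitz constants, $(\chi,g)\mapsto\zeta$ is uniformly continuous for the supremum norms in time.*

(c) *Let $\mathbb X:=L^\infty((0,T)\times O;\mathbb M_D)$. There is $\mu\in\mathbb X^*$ such that*

$$\int_0^T\langle A(\dot\zeta-\dot g),\tau\rangle\,\mathrm dt+\langle\mu,\tau_D\rangle=0\quad\text{for all }\tau\in L^\infty(0,T;S)\text{ with }\tau_D\in\mathbb X,$$

*and $\langle\mu,(\chi+\zeta)_D-\kappa\rangle\ge0$ for all $K$-valued $\kappa\in\mathbb X$. Furthermore,*

$$\|\zeta(t)\|_A^2\le2\int_0^t\langle A\dot g,\zeta\rangle\,\mathrm dt',\qquad\|\mu\|\le2\int_0^T\langle A\dot g,\zeta\rangle\,\mathrm dt-\|\zeta(T)\|_A^2.\tag{4.2}$$

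*Proof.* Let $|\chi_1|,|\chi_2|\le\frac12$ and $a:=\|\chi_1-\chi_2\|_{L^\infty}>0$. If $(\chi_1+\tau)_D\in K$, then

$$\chi_2+\frac{\tau}{1+2a}=\frac1{1+2a}(\chi_1+\tau)+\frac{2a}{1+2a}\Big(\chi_2+\frac{\chi_2-\chi_1}{2a}\Big)$$

also has deviatoric part in $K$. Consider the closed convex set $(\mathscr C(t)\cap\{\|\tau\|_A\le M\})-g(t)$. In the Hausdorff distance, it therefore depends on $\chi(t)$ and $g(t)$ with Lipschitz constants $2M$ and $1$.

By Moreau's theorem, a closed convex set moving with Lipschitz constant $L$ in a Hilbert space sweeps each of its initial points along a unique $L$-Lipschitz curve. Let $\rho$ be the curve starting from $0$, and let $\zeta:=\rho+g$. Then (4.1) holds when $\|\tau\|_A\le M$. The choice $\tau=0$ gives the first inequality in (4.2), hence $\|\zeta\|_A\le\operatorname{Var}g<M$. By convexity, (4.1) then holds on all of $\mathscr C(t)$. Uniqueness follows by adding the inequalities for two solutions.

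If two moving sets stay at distance at most $\delta$, the same addition gives

$$\tfrac{\mathrm d}{\mathrm dt}\|\rho_1-\rho_2\|_A^2\le2\delta\,(\|\dot\rho_1\|_A+\|\dot\rho_2\|_A).$$

This proves (b).

For (c), let $\gamma$ be the Minkowski functional of $\{\kappa\in\mathbb X:\chi_D+\kappa\in K\text{ a.e.}\}$, so that $\gamma\le2\|\cdot\|_{\mathbb X}$. Set

$$\mathscr L(\tau):=-\int_0^T\langle A(\dot\zeta-\dot g),\tau\rangle\,\mathrm dt,\qquad m:=\mathscr L(\zeta)\ge0.$$

By (4.1) and homogeneity, $\mathscr L(\tau)\le m\,\gamma(\tau_D)$ for the fields $\tau$ in the statement. In particular, $\mathscr L(\tau)$ depends only on $\tau_D$. By the Hahn–Banach Theorem it extends to $\mu\in\mathbb X^*$ with $\mu\le m\gamma$. For $K$-valued $\kappa$ we get $\langle\mu,\kappa-\chi_D\rangle\le m=\langle\mu,\zeta_D\rangle$. Finally $\|\mu\|\le2m$, which is the second inequality in (4.2). $\square$

**Local evolutions.** We isolate the properties that are used in Sections 5 and 6.

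**Definition 4.2.** A *local evolution* in a cube $O$ is a pair $(\sigma,\mu)$, with $\sigma\in\operatorname{Lip}([0,T];L^2(O;\mathbb M))$ and $\mu\in\mathbb X^*$, such that $\sigma(0)=0$, $\sigma(t)$ is equilibrated in $O$, $\sigma_D\in K$ a.e., and the following hold.

(CP) *Compatibility*: $\int_0^T\langle A\dot\sigma,\tau\rangle\,\mathrm dt+\langle\mu,\tau_D\rangle=0$ for every $\tau\in L^\infty(0,T;L^2)$ such that $\tau_D\in\mathbb X$, and $\tau(t)$ is equilibrated and supported in a fixed compact subset of $O$.

(MW) *Maximal plastic work*: $\langle\mu,\sigma_D-\kappa\rangle\ge0$ for every $K$-valued $\kappa\in\mathbb X$.

For a measurable set $F\subset(0,T)\times O$ we define $V(F):=\sup\{\langle\mu,\kappa\rangle:|\kappa|\le1_F\}$. For $F\subset O$, the *cumulated plastic strain* in $F$ is $V(F):=V((0,T)\times F)$.

The set function $V$ is finitely additive and vanishes on null sets. Local evolutions can be restricted to smaller cubes. They are preserved by the change of variables $x=ze_3+ry$, under which $V$ is divided by $r^3$.

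**Lemma 4.3.** *Let $(\sigma,\mu)$ be a local evolution in $O$.*

(a) *Let $\vartheta\colon(0,T)\times O\to[0,1]$ and $h$ be measurable, and let $\delta\ge0$. Assume that $K$ contains the closed ball with centre $h_D$ and radius $\delta$ a.e. on $\{\vartheta>0\}$. Then*

$$\langle\mu,\vartheta(\sigma-h)_D\rangle\ge\delta\,V(\{\vartheta=1\}).$$

(b) *If $O'\subset O$ is open and $|\sigma|\le\frac12$ a.e. in $(0,T)\times O'$, then $V(O')=0$ and $\sigma(t)$ is elastic in $O'$ for every $t$.*

*Proof.* For (a), use (MW) with $\kappa=(1-\vartheta)\sigma_D+\vartheta(h_D+\delta\kappa')$, where $|\kappa'|\le1_{\{\vartheta=1\}}$. For (b), part (a) with $h=\sigma$ and $\vartheta=1_{O'}$ gives $V(O')=0$. By (CP), $A\sigma(t)$ is then orthogonal to all divergence-free fields in $C_c^\infty(O'\setminus\Gamma;\mathbb M)$. This implies the compatibility equations. $\square$

**Proposition 4.4.** *For small $\varepsilon$, the stress $\sigma_\varepsilon$ exists, is unique, and is part of a local evolution in $Q_4$. As $\varepsilon\to0$,*

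$$[\sigma_\varepsilon-\varepsilon\sigma^e]_{L^2(U)}=o(\varepsilon),\qquad V_\varepsilon(Q_4)=o(\varepsilon^2).\tag{4.3}$$

*Proof.* Let $g:=\sigma^e-\chi$. Apply Lemma 4.1 to the data $(\varepsilon\chi,\varepsilon g)$, and write the solution as $\varepsilon\zeta_\varepsilon$. Then (4.1) is equivalent to Definition 2.3 for $\sigma_\varepsilon=\varepsilon(\chi+\zeta_\varepsilon)$. The test fields in (CP) take values in $S$ and are orthogonal to $A\dot\sigma^e$, so we obtain a local evolution.

We claim that $S\cap L^\infty$ is dense in $S$. Let $e\in L^2$ be orthogonal to $S\cap L^\infty$, which is the annihilator of $E\mathscr V\subset L^1$. Then $Ev_j\to e$ in $L^1$ for some $v_j\in\mathscr V$. By the Poincaré–Korn inequality and the trace theorem in $LD$ [21], the $v_j$ converge to a field $v$ with $Ev=e$ and $v=0$ on $\partial_D\Omega$. Korn's inequality gives $v\in\mathscr V$. Hence $e\perp S$, which proves the claim.

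Given $\delta>0$, we can thus choose a step function $\tilde g\colon[0,T]\to S\cap L^\infty$ with $\|\tilde g(t)-g(t)\|_A\le\delta$. For small $\varepsilon$, the field $\varepsilon\tilde g(t)$ is admissible in (4.1). Since $\operatorname{Lip}(\zeta_\varepsilon-g)\le C_*$,

$$\tfrac12\tfrac{\mathrm d}{\mathrm dt}\|\zeta_\varepsilon-g\|_A^2\le\langle A(\dot\zeta_\varepsilon-\dot g),\tilde g-g\rangle\le C_*\delta.$$

Therefore $\zeta_\varepsilon\to g$ in $L^2$, uniformly in time. The first assertion in (4.3) follows from (3.3). By (4.2),

$$\limsup_{\varepsilon\to0}\varepsilon^{-2}\|\mu_\varepsilon\|\le2\int_0^T\langle A\dot g,g\rangle\,\mathrm dt-\|g(T)\|_A^2=0.\qquad\square$$

**Proposition 4.5.** *The boundary layer solution $\sigma=k\cdot\Sigma+\rho$ exists and is unique. For every $r>0$ it is part of a local evolution in $Q_r$, with*

$$\sup_t\|\rho(t)\|^2_{L^2(\mathbb R^2)}+r^{-1}V(Q_r)\le C(k^*)^3\operatorname{Var}k.\tag{4.4}$$

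*On sets where $\operatorname{Lip}(k)$ is bounded, $\operatorname{Lip}(\rho)$ is bounded and $k\mapsto\rho$ is uniformly continuous for the supremum norms in time.*

*Proof.* The in-plane part of $\Sigma^j$ has an Airy function homogeneous of degree $\frac32$, which vanishes with its gradient on the crack faces. The antiplane part has a stress function homogeneous of degree $\frac12$, which also vanishes there. Multiply these two functions, and the component $\Sigma^j_{33}$, by a cutoff at scale $\lambda$ that equals $0$ in $Q'_{\lambda/2}$ and $1$ outside $Q'_\lambda$. We obtain equilibrated fields $\Sigma^j_\lambda$ such that

$$\Sigma^j_\lambda=\Sigma^j\text{ outside }Q'_\lambda,\qquad|\Sigma^j_\lambda|\le C\lambda^{-1/2},\qquad\|\Sigma^j-\Sigma^j_\lambda\|_{L^2(\mathbb R^2)}\le C\lambda^{1/2}.$$

For $\lambda\ge C(k^*)^2$, Lemma 4.1 applies in $S_\infty$ with $\chi=k\cdot\Sigma_\lambda$ and $g=k\cdot(\Sigma-\Sigma_\lambda)$. Its solution is $\zeta=\rho+g$. This gives existence and uniqueness. Using one $\lambda$ for a whole family of functions $k$, it also gives the last assertion.

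Lemma 3.1, rescaled, yields

$$\|\sigma(t)\|_{L^2(Q'_R)}\le CR\quad\text{for every }R>0.\tag{4.5}$$

Assume $k^*>0$, the other case being trivial, and take $\lambda=C(k^*)^2$. Then $|\langle A\dot g,\zeta\rangle|\le C|\dot k|\lambda^{3/2}$. By (4.2), both $\|\rho(t)\|_{L^2}^2$ and $\|\mu\|$ are at most $C(k^*)^3\operatorname{Var}k$.

On $Q_r$ we use the multiplier $\kappa\mapsto\langle\mu,\int_{-r}^r\kappa\,\mathrm dx_3\rangle$, whose norm is at most $2r\|\mu\|$. Condition (MW) holds because averages of $K$-valued fields are $K$-valued. If $\tau$ is as in (CP), then $\int\tau\,\mathrm dx_3\in S_\infty$ and $\langle A\Sigma^j,\tau\rangle=0$. Hence (CP) holds too. $\square$

## 5. A CRITERION FOR THE ABSENCE OF PLASTIC FLOW

Let $(\sigma,\mu)$ be a local evolution in $O$. For $B_r(x)\subset O$ we set

$$\Psi(x,r):=r^{-3/2}\Big(\sup_t\|\sigma(t)\|_{L^2(B_r(x))}+V(B_r(x))^{1/2}\Big).$$

**Theorem 5.1.** *There is $\alpha_0>0$, depending only on $A$ and $K$, with the following property. If $r\le d(x)$ and $\Psi(x,r)\le\alpha_0$, then*

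$$\Psi(x,r')\le C\,\Psi(x,r)\quad\text{for every }r'\le r.\tag{5.1}$$

*Moreover, $|\sigma(t;x)|\le\frac12$ whenever $x$ is a Lebesgue point of $\sigma(t)$.*

We first consider two model situations. If $B_r(x)\cap\Gamma=\emptyset$, we put $G_s:=B_s(x)$ for $s\le r$. If $x\in\Gamma$ and $r\le d(x)$, we let $G_s$ be the half of $B_s(x)\setminus\Gamma$ on a fixed side of $\Gamma$. In both cases, we choose smooth domains $W_s$, all similar to a fixed one, with $G_{s/2}\subset W_s\subset G_{3s/4}$. We define

$$h_s:=\sigma-\Pi_{W_s}\sigma,\qquad\beta(s):=s^{-3/2}\sup_t\|\sigma(t)\|_{L^2(G_s)},\qquad\omega(s):=s^{-3}V(G_s).$$

By (3.1), $|h_s|\le C\beta(s)$ in $G_{s/4}$.

**Lemma 5.2.** *There is $c>0$ such that, if $\beta(s)\le c$ and $\omega(s)\le1$, then*

$$s^{-3}\sup_t\|\sigma(t)-h_s(t)\|^2_{L^2(G_{s/8})}\le C\omega(s),\qquad\omega(s/16)\le C\omega(s)^{5/4}.$$

*Proof.* By scaling, let $s=1$. Write $W=W_1$, $h=h_1$, $\omega=\omega(1)$, and $\rho:=\Pi_W\sigma$. We choose $c$ so that $|h|\le\frac12$ in $G_{1/4}$.

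For $a\in\{\frac14,\frac18\}$, take $\varphi\in C^\infty_c(B_a(x);[0,1])$ with $\varphi=1$ on $B_{a/2}(x)$. We have $\Pi_W(\varphi\rho)=\varphi\rho-A^{-1}Eu$. Since $\rho\in S(W)$, the function $u$ solves the traction problem

$$\langle A^{-1}Eu,Ev\rangle=-\langle\rho\nabla\varphi,v\rangle\quad\text{for every }v\in H^1(W;\mathbb R^3).$$

The $W^{2,4}$ estimate for this problem [1] gives $\|Eu\|_{L^\infty(W)}\le C\|\rho\|_{L^4(G_a)}$. The right-hand side is bounded by Lemma 3.1.

We may therefore test (CP) with $1_{(0,t)}\Pi_W(\varphi\rho)$. By the symmetry of the projection,

$$\langle A\dot\sigma,\Pi_W(\varphi\rho)\rangle=\langle A\dot\rho,\varphi\rho\rangle=\tfrac12\tfrac{\mathrm d}{\mathrm dt}\langle A\rho,\varphi\rho\rangle.$$

Hence

$$\tfrac12\langle A\rho(t),\varphi\rho(t)\rangle+\langle\mu,1_{(0,t)\times W}\,\varphi(\sigma-h)_D\rangle=\langle\mu,1_{(0,t)\times W}(A^{-1}Eu)_D\rangle.$$

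Lemma 4.3(a), with $\delta=\frac12$, yields

$$\sup_t\|\rho\|^2_{L^2(G_{a/2})}+V(G_{a/2})\le C\,\omega\,\sup_t\|\rho\|_{L^4(G_a)}.\tag{5.2}$$

For $a=\frac14$, this is the first claim. By Lemma 3.1 it follows that $\sup_t\|\rho\|_{L^4(G_{1/8})}\le C\omega^{1/4}$. Then (5.2) with $a=\frac18$ gives the second claim. $\square$

*Proof of Theorem 5.1.* In either model situation, let $s_j:=16^{-j}r$ and $\alpha:=\beta(r)+\omega(r)^{1/2}$. Let $H_j$ be the supremum of $|h_{s_j}|$ on $[0,T]\times G_{s_j/4}$, so that $H_0\le C\alpha$.

The restriction of $h_{s_j}$ to $W_{s_{j+1}}$ lies in the kernel of $\Pi_{W_{s_{j+1}}}$. Thus

$$h_{s_{j+1}}-h_{s_j}=(\mathrm{Id}-\Pi_{W_{s_{j+1}}})(\sigma-h_{s_j}).$$

If Lemma 5.2 applies at the scale $s_j$, this identity and (3.1) give

$$H_{j+1}\le H_j+C\omega(s_j)^{1/2},\qquad\beta(s_{j+1})\le C\big(H_j+\omega(s_j)^{1/2}\big),\qquad\omega(s_{j+1})\le C\omega(s_j)^{5/4}.$$

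For small $\alpha$, induction shows that $\omega(s_j)\le4^{-j}\alpha^2$ and $H_j+\beta(s_j)\le C\alpha$, so the lemma applies at every step. This proves (5.1) in the model situations.

In general, let $\varrho:=\operatorname{dist}(x,\Gamma)$. If $\varrho\ge r/4$, we start from $B_{r/4}(x)$. Otherwise, let $\bar x$ be the point of $\Gamma$ nearest to $x$. The ball $B_{r/2}(\bar x)\subset B_r(x)$ is in the second model situation. For $\varrho\le r'\le r/4$ we deduce

$$\Psi(x,r')\le C\Psi(\bar x,2r')\le C\Psi(x,r).$$

For $r'<\varrho$ we use the first model situation in $B_\varrho(x)$. This proves (5.1). The last assertion follows by letting $r'\to0$ and decreasing $\alpha_0$. $\square$

## 6. ESTIMATES NEAR THE CRACK FRONT

All cubes in this section are centred at a point of the front, which we take to be the origin. We use the scale-invariant quantities

$$X_r(f):=r^{-3/2}[f]_{L^2(Q_r)},\qquad Y_r(f):=r^{-5/2}[f]_{L^{6/5}(Q_r)},\qquad\Phi(r):=X_r(\sigma)+\big(r^{-3}V(Q_r)\big)^{1/2}.$$

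**Caccioppoli inequalities.** The next lemma replaces a local estimate of the stress rate.

**Lemma 6.1.** *Let $\overline Q_r\subset O$. Every local evolution in $O$ satisfies*

$$\Phi(r/2)^2\le C\,\Phi(r)\,Y_r(\sigma)+C\,\Phi(r)^{5/2}.\tag{6.1}$$

*For two local evolutions in $O$, the difference $\eta:=\sigma_1-\sigma_2$ satisfies*

$$\sup_t\|\eta(t)\|^2_{L^2(Q_{r/2})}\le Cr^3X_r(\eta)Y_r(\eta)+CX_r(\eta)^{1/2}(V_1+V_2)(Q_r).\tag{6.2}$$

*Proof.* Let $r=1$. For $I=[s,t]$, put

$$X_I:=[\sigma]_{L^2(Q_1),I},\qquad Y_I:=[\sigma]_{L^{6/5}(Q_1),I},\qquad V_I:=V(I\times Q_1).$$

Let $\xi:=\sigma-\sigma(s)$. By Lemmas 3.1 and 3.2, we have $[b(\xi)]_{L^2,I}\le CY_I$ and $|b(\xi)|\le CX_I^{1/2}$ on $I$. We test (CP) with $1_I(\theta\xi+b(\xi))$ and use (3.4). This gives

$$\tfrac12\langle A\xi(t),\theta\xi(t)\rangle+\langle\mu,1_I\theta\xi_D\rangle\le CX_IY_I+CX_I^{1/2}V_I.\tag{6.3}$$

The second term on the left is nonnegative, by Lemma 4.3(a) with $h=\sigma(s)$ and $\delta=0$. Hence

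$$\|\sigma(t)-\sigma(s)\|^{3/2}_{L^2(Q_{1/2})}\le C\big(X_I^{3/2}\big)^{1/2}\big(Y_I^{3/2}\big)^{1/2}+C\big(X_I^{3/2}\big)^{1/4}V_I^{3/4}.$$

We sum over a partition of $[0,T]$. Hölder's inequality and superadditivity give

$$[\sigma]^2_{L^2(Q_{1/2})}\le CX_1(\sigma)Y_1(\sigma)+CX_1(\sigma)^{1/2}V(Q_1).$$

For $I=[0,T]$ we have $\xi=\sigma$, so the second term in (6.3) is at least $V(Q_{1/2})$. This completes the proof of (6.1).

For (6.2), test both evolutions with $1_{(0,t)}(\theta\eta+b(\eta))$ and subtract. By Lemma 4.3(a), $\langle\mu_1-\mu_2,1_{(0,t)}\theta\eta_D\rangle\ge0$. The terms containing $b(\eta)$ are estimated as in (6.3). $\square$

**Fields that are elastic outside a thin tube.** The following two lemmas do not involve time.

**Lemma 6.2.** *Let $0<\lambda\le r/100$. Let $\tau$ be equilibrated in $Q_r$ and elastic in $Q_r\setminus N_\lambda$, and put $m:=r^{-1}\|\tau\|_{L^2(Q_r\cap N_{2\lambda})}$. There is a field $h$, elastic in $Q_{r/2}$, such that*

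$$r^{-1}\|\tau-h\|_{L^2(Q_{r/2})}\le Cm,\qquad r^{-2}\|\tau-h\|_{L^{6/5}(Q_{r/2})}\le C(\lambda/r)^{2/5}m.$$

*Proof.* Let $r=1$. The set $(Q_1\setminus N_\lambda)\setminus\Gamma$ is simply connected, so $A\tau=Eu$ there, with $u\in H^1$. We first extend $u$ into the tube.

For integers $i$ with $|i|\lambda\le\frac34$, let $P_i:=Q_{2\lambda}(i\lambda)$. Korn's inequality on $(P_i\setminus N_\lambda)\setminus\Gamma$ provides rigid motions $a_i$ such that

$$\|u-a_i\|_{L^2(P_i\setminus N_\lambda)}\le C\lambda\|\tau\|_{L^2(P_i)},\qquad\|a_i-a_{i+1}\|_{L^2(P_i)}\le C\lambda\|\tau\|_{L^2(P_i\cup P_{i+1})}.$$

The second inequality follows from the first by comparison on the overlap. Let $\varphi_i(x_3)$ be the hat functions with nodes $i\lambda$. Let $\psi(x')\in[0,1]$ vanish on $N_\lambda$ and equal $1$ outside $N_{2\lambda}$, with $|\nabla\psi|\le C/\lambda$. Then

$$\tilde u:=\psi u+(1-\psi)\sum_i\varphi_ia_i$$

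belongs to $H^1(Q_{1/2}\setminus\Gamma;\mathbb R^3)$, and $\|E\tilde u\|_{L^2(Q_{1/2}\cap N_{2\lambda})}\le Cm$. Thus $F:=(\tau-A^{-1}E\tilde u)1_{Q_{1/2}}$ is supported in $N_{2\lambda}$, and $\|F\|_{L^2}\le Cm$.

Let $\Pi:=\Pi_{Q_1\setminus\Gamma}$ and $h:=\tau-\Pi F$. The field $h$ is equilibrated, and in $Q_{1/2}$ it equals $A^{-1}E\tilde u+(F-\Pi F)$. So it is elastic there, and the $L^2$ estimate holds.

To prove the other estimate, let $F_i$ be the restriction of $F$ to $\{|x_3-i\lambda|\le\lambda/2\}$. Let $4\lambda\le R\le\frac14$, and let $\xi\in L^2(Q_1;\mathbb M)$ vanish in $Q_R(i\lambda)$. Then $\Pi\xi$ is elastic in $Q_R(i\lambda)$. By (3.2), $\|\Pi\xi\|_{L^2(P_i)}\le C(\lambda/R)\|\xi\|_{L^2}$. By duality,

$$\|\Pi F_i\|_{L^2(Q_1\setminus Q_R(i\lambda))}\le C\frac\lambda R\|F_i\|_{L^2}.$$

On a set of volume $CR^3$ we have $\|\cdot\|_{L^{6/5}}\le CR\|\cdot\|_{L^2}$. Summing over $Q_{4\lambda}(i\lambda)$ and the dyadic shells around it, we find

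$$\|\Pi F_i\|_{L^{6/5}(Q_1)}\le C\lambda|\log\lambda|\,\|F_i\|_{L^2}.$$

There are at most $C/\lambda$ indices $i$. Therefore

$$\|\Pi F\|_{L^{6/5}}\le C\lambda^{1/2}|\log\lambda|\,m\le C\lambda^{2/5}m.\qquad\square$$

We now compare these approximations on consecutive scales, as in Campanato's method.

**Lemma 6.3.** *Let $r_j:=2^{-j}r_0$ and $0<\lambda_j\le r_j/100$ for $j=0,\dots,n$. Let $\tau$ be equilibrated in $Q_{r_0}$ and elastic in each $Q_{r_j}\setminus N_{\lambda_j}$. Set*

$$m_j:=r_j^{-1}\|\tau\|_{L^2(Q_{r_j}\cap N_{2\lambda_j})},\qquad\mathfrak m:=r_0^{-1}\|\tau\|_{L^2(Q_{r_0})}+\sum_{j=0}^n(\lambda_j/r_j)^{2/5}m_j.$$

*Then, for $r:=r_n/4$,*

$$r^{-2}\|\tau\|_{L^{6/5}(Q_r)}\le C\mathfrak m,\qquad r^{-1}\|\tau\|_{L^2(Q_r)}\le C(\mathfrak m+m_n).$$

*If $\tau$ depends on time and satisfies the assumptions for every $t$, the same estimates hold with all norms replaced by the corresponding $\frac32$-variations.*

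*Proof.* Let $h_j$ be given by Lemma 6.2 in $Q_{r_j}$. The difference $h_j-h_{j-1}$ is elastic in $Q_{r_j/2}$. By (3.2), in $Q_{r_j/4}$ we have

$$|h_j-h_{j-1}|\le C\big((\lambda_j/r_j)^{2/5}m_j+(\lambda_{j-1}/r_{j-1})^{2/5}m_{j-1}\big)\,d^{-1/2}.$$

Likewise, $|h_0|\le Cr_0^{-1}\|\tau\|_{L^2(Q_{r_0})}d^{-1/2}$ in $Q_{r_0/4}$. Summation gives $|h_n|\le C\mathfrak m\,d^{-1/2}$ in $Q_r$. Adding the estimates for $\tau-h_n$, we obtain both inequalities. The last assertion follows by applying them to the increments of $\tau$. $\square$

**Confinement of the plastic zone.** We can now iterate down to the sharp scale.

**Theorem 6.4.** *Let $(\sigma,\mu)$ be a local evolution in $Q_{r_0}$, and let $\Lambda>0$ satisfy $\Phi(r_0)\le\Lambda r_0^{-1/2}$. Then*

$$\Phi(r)\le C\Lambda r^{-1/2}\quad\text{for }\Lambda^2\le r\le r_0.\tag{6.4}$$

*Moreover, $|\sigma(t;x)|\le\frac12$ at every Lebesgue point $x$ of $\sigma(t)$ with $x_3=0$ and $C_1\Lambda^2\le d(x)\le r_0/2$.*

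*Proof.* Let $r_j:=2^{-j}r_0$ and $a_j:=M\Lambda r_j^{-1/2}$. A large constant $M$ and a small constant $\alpha_1$ will be chosen below. For large $M$ we have $\Phi(r_j)\le a_j$ for $j\le3$. We claim that

$$\Phi(r_j)\le a_j\ \text{ for }j\le n\quad\text{and}\quad a_n\le\alpha_1\qquad\Longrightarrow\qquad\Phi(r_{n+4})\le a_{n+4}.\tag{6.5}$$

For $j\le n$, put $\lambda_{j+1}:=C_2a_j^{2/3}r_j$. If $\alpha_1$ is small in terms of $C_2$, then $\lambda_{j+1}\le r_{j+1}/100$. For $x\in Q_{r_{j+1}}\setminus N_{\lambda_{j+1}}$,

$$\Psi(x,\lambda_{j+1})\le(r_j/\lambda_{j+1})^{3/2}\,\Phi(r_j)\le C_2^{-3/2}.$$

We fix $C_2:=\alpha_0^{-2/3}$. By Theorem 5.1 and Lemma 4.3(b), $\sigma(t)$ is elastic in $Q_{r_{j+1}}\setminus N_{\lambda_{j+1}}$ for every $t$.

Apply Lemma 6.3 with the radii $r_1,\dots,r_{n+1}$. Since $a_j$ increases geometrically,

$$r_{n+3}^{1/2}\,Y_{r_{n+3}}(\sigma)\le C\Lambda+C\sum_{j=0}^na_j^{4/15}\,r_j^{1/2}\Phi(r_j)\le C\Lambda\big(1+M\alpha_1^{4/15}\big).$$

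Moreover, $\Phi(r_{n+3})\le Ca_n$. By (6.1),

$$\Phi(r_{n+4})^2\le Ca_n^2\big(M^{-1}+\alpha_1^{4/15}+\alpha_1^{1/2}\big),$$

where $C$ is independent of $M$ and $\alpha_1$. Taking $M$ large and $\alpha_1$ small, we obtain (6.5).

By induction, $\Phi(r_j)\le a_j$ if $j=0$ or $r_j\ge(M\Lambda/\alpha_1)^2$. Every $r\in[\Lambda^2,r_0]$ satisfies $r\le r_j\le Cr$ for one of these indices, so (6.4) follows.

Finally, if $x_3=0$, then $B_{d(x)}(x)\subset Q_{2d(x)}$. For $x$ as in the statement we get $\Psi(x,d(x))\le C\Lambda d(x)^{-1/2}\le\alpha_0$, provided $C_1$ is large. We conclude by Theorem 5.1. $\square$

## 7. PROOF OF THE MAIN RESULT

We begin with the boundary layer problem, whose properties enter the proof of Theorem 2.6.

*Proof of Theorem 2.5.* Existence and uniqueness are contained in Proposition 4.5. If $x_3=0$ and $r=d(x)$, then (4.4), applied in $Q_{2r}$, gives

$$\Psi(x,r)\le Ck^*r^{-1/2}+C(k^*)^{3/2}(\operatorname{Var}k)^{1/2}\,r^{-1}.$$

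Since $k^*\le\operatorname{Var}k$, the upper bound follows from Theorem 5.1 and Lemma 4.3(b).

Assume now that $\sigma(t)$, and hence $\rho(t)$, is locally elastic outside $N_\lambda$. Apply Lemma 6.3 to $\rho(t)$ with $\lambda_j=\lambda$, a fixed $r\ge25\lambda$, and $r_0=2^{n+2}r$. We have

$$m_j\le Cr_j^{-1/2}\|\rho(t)\|_{L^2(Q'_{2\lambda})},\qquad r_0^{-1}\|\rho(t)\|_{L^2(Q_{r_0})}\to0\ \text{ as }n\to\infty.$$

Letting $n\to\infty$ and then $r\to\infty$, and using (4.5), we get

$$\|\rho(t)\|_{L^2(\mathbb R^2)}\le C\|\rho(t)\|_{L^2(Q'_{2\lambda})}\le C\big(|k(t)|\lambda^{1/2}+\lambda\big).$$

On the other hand, (4.5) and the linear independence of the $\Sigma^j$ give

$$\|\rho(t)\|_{L^2(Q'_R)}\ge c\,|k(t)|R^{1/2}-CR.$$

If $R$ is a small multiple of $|k(t)|^2$, the right-hand side is at least $c|k(t)|^2$. The two inequalities imply $|k(t)|^2\le C\lambda$. $\square$

*Proof of Theorem 2.6.* The constants $C_*$ below are independent of $\varepsilon$, $\delta$, $z$, and $R$.

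*Step 1: the upper bound in* (i). We apply Proposition 2.2 to the increments of $\sigma^e$. For $|z|\le2$ and $r\le1$, this gives

$$[\sigma^e-k(\cdot,z)\cdot\Sigma]_{L^2(Q_r(z))}\le C_*r^{5/4}.$$

Let $\delta\in(0,1)$. By (4.3), there is $r_\delta\in(0,\frac12]$ such that, for small $\varepsilon$ and all $|z|\le2$,

$$r_\delta^{-1}\Big([\sigma_\varepsilon-\varepsilon k(\cdot,z)\cdot\Sigma]_{L^2(Q_{r_\delta}(z))}+V_\varepsilon(Q_{r_\delta}(z))^{1/2}\Big)\le\varepsilon\delta.\tag{7.1}$$

Hence Theorem 6.4 applies in $Q_{r_\delta}(z)$ with

$$\Lambda(z):=\varepsilon\big(C\operatorname{Var}k(\cdot,z)+\delta\big).$$

It shows that $|\sigma_\varepsilon|\le\frac12$ a.e. where $C_1\Lambda(x_3)^2\le d(x)\le r_\delta/2$. For $x\in Q_2$ with $d(x)\ge r_\delta/2$, we have $\Psi(x,r_\delta/2)\le C_*\varepsilon r_\delta^{-3/2}$. So Theorem 5.1 gives the same bound there for small $\varepsilon$. Since $\delta$ is arbitrary, the last inequality in (i) follows. The inequality $r_\varepsilon\le R_\varepsilon$ follows from Lemma 4.3(b).

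Taking $\delta=\frac12$, and using (6.4), we also find a constant $\ell\ge1$ such that, for small $\varepsilon$,

$$|\sigma_\varepsilon|\le\tfrac12\ \text{ a.e. in }Q_2\setminus N_{\ell\varepsilon^2},\qquad\Phi(2\ell\varepsilon^2)\le C_*\ \text{ at every centre }ze_3,\ |z|\le2.\tag{7.2}$$

By Theorem 2.5, we may choose $\ell$ so that all the fields $\sigma^z(t)$, $|z|\le2$, are elastic outside $N_\ell$.

*Step 2: stretched variables.* Fix $|z|\le1$ and $\delta\in(0,1)$. Let $R_0:=r_\delta\varepsilon^{-2}$, and define on $Q_{R_0}$

$$\hat\sigma(t;y):=\sigma_\varepsilon(t;ze_3+\varepsilon^2y),\qquad\tau_1:=\hat\sigma-k(\cdot,z)\cdot\Sigma,\qquad\tau_2:=\sigma^z-k(\cdot,z)\cdot\Sigma.$$

Both $\tau_i$ are equilibrated, and elastic outside $N_\ell$. By (7.1) and Proposition 4.5, $R_0^{-1}[\tau_i]_{L^2(Q_{R_0})}\le\delta$ for small $\varepsilon$.

For $1\le R\le R_0$, the set $Q_R\cap N_{2\ell}$ is covered, up to a null set, by at most $CR$ cubes $Q_{2\ell}(z')$. On each of them, the $\frac32$-variation of $\tau_i$ and the cumulated plastic strain $\hat V$ of $\hat\sigma$ are at most $C_*$, by (7.2) and Proposition 4.5. Moreover, $\hat V$ vanishes outside $N_\ell$. Since $(\sum_j c_j^2)^{3/4}\le\sum_jc_j^{3/2}$ for $c_j\ge0$, we obtain

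$$[\tau_i]_{L^2(Q_R\cap N_{2\ell})}\le C_*R^{2/3},\qquad\hat V(Q_R)\le C_*R.\tag{7.3}$$

Now apply Lemma 6.3 with $\lambda_j=\ell$. For $25\ell\le R\le R_0/4$ it gives

$$[\tau_i]_{L^{6/5}(Q_R)}\le C_*R^2\big(\delta+R^{-11/15}\big),\qquad[\tau_i]_{L^2(Q_R)}\le C_*R\big(\delta+R^{-1/3}\big).\tag{7.4}$$

*Step 3: proof of* (ii). Let $y=(y',0)\notin\Gamma$, with $R:=2|y'|$ in the range of (7.4). The field $\tau_1(t)$ is elastic in $B_{R/4}(y)\subset Q_R$. By (3.1),

$$|\tau_1(t;y)|\le C_*|y'|^{-1/2}\big(\delta+|y'|^{-1/3}\big).$$

In the original variables, $|y'|^{-1/2}=\varepsilon d(x)^{-1/2}$, and the estimate holds for $13\ell\varepsilon^2\le d(x)\le r_\delta/8$. It is uniform in $z$ and $t$, and $\delta$ is arbitrary. This proves (ii).

*Step 4: proof of* (iii). Fix $R\ge25\ell$ and take $\delta=1/R$. For small $\varepsilon$, the difference $\eta:=\hat\sigma-\sigma^z=\tau_1-\tau_2$ satisfies, by (7.4),

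$$X_R(\eta)\le C_*R^{-5/6},\qquad Y_R(\eta)\le C_*R^{-37/30}.$$

Both stresses are parts of local evolutions in $Q_{2R}$. By (7.3) and (4.4), their cumulated plastic strains are at most $C_*R$. Therefore (6.2) yields

$$\sup_t\|\hat\sigma(t)-\sigma^z(t)\|^2_{L^2(Q_{R/2})}\le C_*\big(R^{14/15}+R^{7/12}\big)\le C_*R^{14/15}.\tag{7.5}$$

Let $R\ge2M$. Cover $[-1,1]$ by at most $C/(R\varepsilon^2)$ intervals $J_i$ of length $R\varepsilon^2$, with centres $z_i\in[-1,1]$. By (7.5),

$$\sup_t\sum_i\int_{J_i}\int_{Q'_M}|\sigma_\varepsilon(t;\varepsilon^2y',z)-\sigma^{z_i}(t;y')|^2\,\mathrm dy'\,\mathrm dz\le C_*R^{-1/15}.$$

By Proposition 4.5, the map $z\mapsto\sigma^z$ is uniformly continuous with values in $C([0,T];L^2(Q'_M))$. So $\sigma^{z_i}$ can be replaced by $\sigma^z$, with an error that vanishes as $\varepsilon\to0$. Letting $\varepsilon\to0$ and then $R\to\infty$, we obtain (iii).

*Step 5: the lower bound in* (i). Suppose that $r_\varepsilon(J)<\lambda\varepsilon^2$ along a sequence $\varepsilon\to0$. Fix $z\in J$, $t\in[0,T]$, and $M>\lambda$. For each large $R$, choose $\varepsilon$ in the sequence so small that (7.5) holds and $\hat\sigma(t)$ is elastic in $Q_{R/2}\setminus N_\lambda$.

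The cube $Q_{R/2}$ contains at least $R/(4M)$ disjoint cubes $Q_M(z')$. On one of them,

$$\|\hat\sigma(t)-\sigma^z(t)\|^2_{L^2(Q_M(z'))}\le C_*MR^{-1/15}.$$

Translate this cube to the origin, which leaves $\sigma^z$ unchanged, and let $R\to\infty$. We see that $\sigma^z(t)$ is an $L^2(Q_M)$ limit of fields that are elastic in $Q_M\setminus N_\lambda$. Since $M$ is arbitrary, $\sigma^z(t)$ is locally elastic outside $N_\lambda$. Theorem 2.5 gives $\lambda\ge c\,|k(t,z)|^2$. Taking the supremum over $z$ and $t$ completes the proof. $\square$
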